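\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{hyperref}

\def\C{{\mathbf C}}
\def\R{{\mathbf R}}
\def\Q{{\mathbf Q}}
\def\A{{\mathbf A}}
\def\Gm{{\mathbf G}_m}
\def\g{{\mathfrak g}}
\def\h{{\mathfrak h}}
\def\n{{\mathfrak n}}
\def\p{{\mathfrak p}}
\def\Orb{{\mathcal O}}
\def\B{{\mathcal B}}
\def\FC{{\mathcal F}}
\def\K{{\mathcal K}}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title{Fourier coefficients on $E_8$ and automorphic forms of icosahedral type}
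\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi_4$ and $\pi_5$ be unitary cuspidal automorphic representations of $\GL_4$ and $\GL_5$ over an arbitrary number field. We prove that $L(s,\pi_4\otimes\wedge^2\pi_5)$ has a pole at $s=1$ exactly when, up to twist, $\pi_4$ and $\pi_5$ correspond to the Artin representations of a quintic extension with Galois group $A_5$ or $S_5$. Nothing is assumed at the infinite places. The quintic field is found in the Fourier expansion of a residual Eisenstein series on the split group $E_8$.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
This paper uses Fourier expansions on the exceptional group $E_8$ to attach non-solvable Galois representations to cusp forms that are not assumed to be cohomological, or even algebraic.

\subsection{Fourier coefficients and number fields}
The Fourier coefficients of a modular form on $G_2$ are indexed by cubic rings \cite{GGS02}. Pollack \cite{Pol} made this expansion explicit, and extended it to the Heisenberg parabolic of every quaternionic exceptional group. One reason to want such expansions is that their indices are number fields, so that an automorphic form can single out a field. Kazhdan \cite{Kaz} and Gan--Gurevich--Jiang \cite{GGJ} showed that this happens on $G_2$: each cubic algebra has its own automorphic forms, whose generic coefficients vanish at all other cubic algebras.

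On split $E_8$, the parabolic that plays the same role has a Levi subgroup of type $A_4+A_3$. By Wright--Yukie \cite{WY}, the generic characters of its unipotent radical are classified by quintic algebras, and Bhargava \cite{Bha} related the integral orbits to quintic rings. Most quintic fields are non-solvable, and so cannot be reached by class field theory.

This bears on a prediction of Langlands \cite{Lan04}, that the poles of $L$-functions at $s=1$ detect the image of the parameter of a cusp form. When a pole would force that image to be finite, the cusp form should come from an Artin representation. For $\GL_2$, the dihedral, tetrahedral and octahedral cases are understood through self-twists \cite{KS02}; there the field is a tower of cyclic extensions. In the icosahedral case there is no self-twist. Automorphic conditions that ought to characterize this case are studied in \cite{KS02,Ram09,Ram15}, and Kim \cite{Kim04} treats forms already known to come from a Galois representation. Holomorphic forms of weight one have Galois representations by Deligne--Serre \cite{DS}, but that construction uses the geometry of modular curves. It does not apply to Maass forms, or over a general number field.

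\subsection{The main results}
Let $F$ be a number field, with adele ring $\A$. An \'etale quintic $F$-algebra $K$ determines a homomorphism $\kappa_K:\Gal(\overline F/F)\to S_5$ up to conjugacy. Let $\rho_4$ be the standard four-dimensional representation of $S_5$ twisted by the sign, and let $\rho_5$ be the irreducible five-dimensional representation with trivial determinant. We say that an automorphic representation of $\GL_n(\A)$ \emph{corresponds} to an Artin representation $\rho$ if its Satake parameter at $v$ is $\rho(\Fr_v)$ for all but finitely many $v$.

Let $\pi_4$ and $\pi_5$ be unitary cuspidal automorphic representations of $\GL_4(\A)$ and $\GL_5(\A)$, with central characters $\omega_4$ and $\omega_5$. The partial Euler product $L^S(s,\pi_4\otimes\wedge^2\pi_5)$ has degree $40$. It continues meromorphically to $\C$ by the theory of Eisenstein series \cite{Lan71,Sha}.

\begin{theorem}\label{thm:main}
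Put $\mu=\omega_4^{-2}\omega_5^{-3}$. The following are equivalent.
\begin{enumerate}
\item $L^S(s,\pi_4\otimes\wedge^2\pi_5)$ has a pole at $s=1$.
\item There is a quintic extension $K/F$, with Galois group $A_5$ or $S_5$, such that $\pi_4\otimes\mu^2$ corresponds to $\rho_4\circ\kappa_K$ and $\pi_5\otimes\mu^{-1}$ corresponds to $\rho_5\circ\kappa_K$.
\end{enumerate}
When these hold, $\pi_4\otimes\mu^2$ and $\pi_5\otimes\mu^{-1}$ have infinitesimal character zero at every infinite place.
\end{theorem}

To say where $K$ comes from, let $G$ be the split group of type $E_8$ over $F$, and let $P=MN$ be the parabolic mentioned above. The pair $(\pi_4,\pi_5)$ gives a cuspidal representation of $M(\A)$, and hence an Eisenstein series on $G(\A)$. A generic character $\psi_w$ of $N(F)\backslash N(\A)$ has an associated quintic algebra $K_w$; see section \ref{sec:group}. For an automorphic form $\phi$ on $G(\A)$, set
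\[\phi_w(g)=\int_{N(F)\backslash N(\A)}\phi(ng)\psi_w(n)^{-1}\,dn.\]

\begin{theorem}\label{thm:fourier}
Assume condition (1) of Theorem \ref{thm:main}. Then the Eisenstein series has a pole at $s=1$, with square-integrable residues. Let $\Pi$ be an irreducible summand of the space of residues.
\begin{enumerate}
\item $\Pi$ has no nonzero Fourier coefficient attached to a nilpotent orbit outside the closure of $E_8(a_7)$.
\item For generic $w$, the map $\phi\mapsto\phi_w$ is nonzero on $\Pi$ if and only if $K_w\simeq K$.
\end{enumerate}
\end{theorem}

The proof has four steps. First, the unitarity of $\Pi$ forces the Satake parameters of $(\pi_4,\pi_5)$ to lie in $S_5$. The use of unitarity of residues to study poles is due to Kim and Shahidi \cite{KS99}. We apply it through the Dirac inequality of Barbasch--Ciubotaru--Trapa \cite{BCT}, in the manner of Ciubotaru's spectral gap arguments \cite{Ciu22}. Second, a computation with generalized Gelfand--Graev characters shows that if $\phi_w\ne0$, then $K_w$ splits exactly where the Satake parameter is trivial. The passage to finite groups here follows Barbasch--Moy \cite{BM97}. Third, we show that some generic $\phi_w$ is nonzero. This is the step that produces a field. Finally, a comparison of functional equations matches the remaining Frobenius classes.

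\subsubsection{Cusp forms on $\GL_2$}
For a cuspidal representation $\tau$ of $\GL_2(\A)$ with central character $\omega$, write $A^{2j}\tau=\Sym^{2j}\tau\otimes\omega^{-j}$. The two faithful two-dimensional representations of $\SL_2(\mathbf F_5)$ have the same symmetric cube. Ramakrishnan \cite{Ram15} studied pairs of cusp forms with this property. We show that such a pair always has an icosahedral field behind it.

\begin{corollary}\label{cor:GL2}
Let $\tau,\tau'$ be unitary cuspidal representations of $\GL_2(\A)$ that are not twists of each other. Suppose that $\Sym^3\tau\simeq\Sym^3\tau'$ and that $\Sym^4\tau$ is cuspidal. Then there is a quintic extension $K/F$ with Galois group $A_5$ such that $A^4\tau$ corresponds to $\rho_5\circ\kappa_K$. In particular, for almost all $v$, the ratio of the Satake parameters of $\tau_v$ is a root of unity, of the same order as $\kappa_K(\Fr_v)$. If $F=\Q$ and $\tau$ is generated by a Maass form, then its Laplace eigenvalue is $1/4$.
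\end{corollary}

\subsubsection{The automorphic form of a quintic field}
Read in the other direction, the theorems give a quintic analogue of the forms of \cite{Kaz,GGJ}.

\begin{corollary}\label{cor:examples}
Suppose that $F$ is totally real, that $K/F$ is a quintic extension with Galois group $A_5$, and that no real place of $F$ splits completely in $K$. Then $G(\A)$ has a square-integrable automorphic representation whose generic Fourier coefficients along $N$ are supported exactly on $K$.
\end{corollary}

Two limits should be stated. Theorem \ref{thm:main} goes from automorphic forms to fields; it does not show that every quintic field occurs, which is a case of the strong Artin conjecture. Also, the two classes of $5$-cycles in $A_5$ are conjugate in $S_5$. So Corollary \ref{cor:GL2} identifies $A^4\tau$ with an Artin representation, but does not do so for $\tau$ itself.

\subsection{Outline of paper}
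Section \ref{sec:group} describes the parabolic $P$, its dual, and their relation to $S_5$. Section \ref{sec:residue} constructs $\Pi$. Sections \ref{sec:unitary}, \ref{sec:local} and \ref{sec:nonvanishing} carry out the first three steps above. Section \ref{sec:final} contains the last step and the proofs of the theorems and corollaries. Data on nilpotent orbits and Weyl group characters are taken from \cite[Chapter 13]{Car}.

\section{The group $E_8$ and quintic algebras}\label{sec:group}
In this section we fix notation. The group $S_5$ appears twice, once in $G$ and once in its dual group.

\subsection{The parabolic}
Let $\varpi$ and $Z$ be the fundamental weight and coweight for the fifth simple root of $G$, in Bourbaki's numbering. We normalize lengths so that roots have norm $2$. Then
\[|\varpi|^2=\langle\varpi,Z\rangle=20.\]
The coweight $Z$ defines a grading $\g=\bigoplus_{|k|\le5}\g_k$. Let $P=MN$ be the parabolic with $\mathrm{Lie}(M)=\g_0$ and $\n=\bigoplus_{k>0}\g_k$. The derived group of $M$ is $\SL_4\times\SL_5$. With $V_4,V_5$ the standard representations,
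\begin{equation}\label{eqn:grading}
\g_1=V_4\otimes\wedge^2V_5,\quad \g_2=\wedge^2V_4\otimes\wedge^4V_5,\quad \g_3=\wedge^3V_4\otimes V_5,\quad \g_4=\wedge^3V_5,\quad \g_5=V_4.
\end{equation}
The Weyl group $W$ contains $-1$, so $P$ is conjugate to its opposite $\overline P$.

The group $M$ has an open orbit on $\g_{-1}$, whose elements we call \emph{generic}. They belong to the distinguished nilpotent orbit $\Orb=E_8(a_7)$, with neutral element $2Z$. This orbit has dimension $208$, and its Springer fibers have dimension $16$. It is special, and is its own Lusztig--Spaltenstein dual. Every $F$-rational element of $\Orb$ is $G(F)$-conjugate to a generic element of $\g_{-1}(F)$.

\subsection{Quintic algebras}
Fix a nontrivial character $\psi$ of $F\backslash\A$, and let $B$ be the Killing form. An element $w\in\g_{-1}(F)$ defines the character $\psi_w(\exp X)=\psi(B(w,X))$ of $N(\A)$.

We recall some facts from \cite{WY}; see also \cite{Bha}. A generic $w$ is a $5\times5$ alternating matrix of linear forms in four variables. Its five sub-Pfaffians span the space of quadrics through five points in general position in $\mathbf P^3$. The stabilizer $M_w(\overline F)$ is isomorphic to $S_5$, through its action on these points. Let $K_w$ be the \'etale algebra of functions on the five points. Then $w\mapsto K_w$ is a bijection from generic $M(F)$-orbits to isomorphism classes of \'etale quintic algebras. The Galois group acts on $M_w(\overline F)$ through conjugation by $\kappa_{K_w}$.

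The same description holds over a finite field of large characteristic. We call $w$ \emph{split} if all five points are rational.

\subsection{The dual group}
The dual group $\check G=E_8(\C)$ has the grading $\check\g=\bigoplus\check\g_k$ defined by $\varpi$. The dual Levi $\check M$ acts faithfully on $\check\g_1=\C^4\otimes\wedge^2\C^5$. Thus
\[\check M=(\GL_4(\C)\times\GL_5(\C))/\{(z^{-2},z)\},\qquad M=\{(g_4,g_5)\in\GL_4\times\GL_5:\det g_5=(\det g_4)^2\}.\]
Fix a generic element $\check e\in\check\g_1$, and identify its stabilizer in $\check M$ with $S_5$.

\begin{lemma}\label{lem:S5}
Up to conjugacy, the inclusion $S_5\to\check M$ is given by $(\rho_4,\rho_5)$.
\end{lemma}
\begin{proof}
Let $\mathrm{St}$ be the standard representation of $S_5$. The action on $\mathbf P^3$ is the projectivization of $\mathrm{St}$. Since $\Sym^2\mathrm{St}=1\oplus\mathrm{St}\oplus\rho_5$, the quadrics through the five points afford $\rho_5$. So the inclusion differs from $(\rho_4,\rho_5)$ by a homomorphism from $S_5$ to the center of $\check M$. This homomorphism is trivial, because $S_5$ fixes $\check e$, and $\wedge^2\rho_5=\rho_4\oplus\wedge^2\rho_4$ does not contain $\rho_4\otimes\sgn$.
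\end{proof}

Note that $\det\rho_4=\sgn$, and that the irreducible representations of $S_5$ are
\begin{equation}\label{eqn:irreps}
1,\quad\sgn,\quad\rho_4,\quad\rho_4\otimes\sgn,\quad\rho_5,\quad\rho_5\otimes\sgn,\quad\wedge^2\rho_4.
\end{equation}

\section{The residual representation}\label{sec:residue}
In this section we pass from the pole of the $L$-function to a representation of $G(\A)$. From here through subsection \ref{subsec:orders}, we assume condition (1) of Theorem \ref{thm:main}.

\subsection{The Eisenstein series}
Restrict the cusp forms in $\pi_4\boxtimes\pi_5$ to $M(\A)$, and let $\pi$ be an irreducible constituent. Let $S$ be a finite set of places, containing the infinite ones, outside which all data are unramified. For $v\notin S$, the Satake parameter $t_v\in\check M$ of $\pi$ is the image of the pair of Satake parameters of $\pi_4$ and $\pi_5$. Write $q_v$ for the size of the residue field, and $L_k^S(s)$ for the partial $L$-function of $\pi$ attached to $\check\g_k$. Thus $L_1^S(s)=L^S(s,\pi_4\otimes\wedge^2\pi_5)$.

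\begin{lemma}\label{lem:conv}
For $1\le k\le5$, the function $L^S_k(s)$ is holomorphic and nonzero on $\mathrm{Re}(s)\ge2$.
\end{lemma}
\begin{proof}
By \cite{LRS} there is $\theta<1/2$ such that the Satake parameters of $\pi_4$ and $\pi_5$, and their inverses, are at most $q_v^\theta$ in absolute value. By \eqref{eqn:grading}, the eigenvalues of $t_v$ on $\check\g_k$ are at most $q_v^{3\theta}$. So the terms $\tr(t_v^j)q_v^{-js}$ of $\log L_k^S(s)$ with $j\ge2$ converge absolutely for $\mathrm{Re}(s)>3\theta+1/2$. For $j=1$ we have
\[\tr(t_v\mid\check\g_k)\ll q_v^{2\theta}\big(1+|a_v(\pi_4)|+|a_v(\pi_5)|\big),\]
where $a_v$ is the trace of the Satake parameter. By Rankin--Selberg theory \cite{JS81}, $\sum|a_v(\pi_n)|^2q_v^{-s}$ converges for $s>1$. Hence these terms converge absolutely for $\mathrm{Re}(s)>1+2\theta$.
\end{proof}

Let $E(f,s)$ be the Eisenstein series attached to the normalized induction $\Ind_{P(\A)}^{G(\A)}(\pi\otimes|\varpi|^s)$.

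\begin{proposition}\label{prop:residue}
The Eisenstein series has a pole at $s=1$, and the residues are square-integrable. Any irreducible summand $\Pi$ of the space of residues has the following properties.
\begin{enumerate}
\item For almost all $v$, $\Pi_v$ is spherical with Satake parameter $t_vq_v^{-\varpi}$.
\item The constant term of $\Pi$ along a proper parabolic vanishes unless its Levi subgroup is conjugate to $M$.
\item The constant term $\phi\mapsto\phi_N$ is nonzero on $\Pi$ and is cuspidal on $M$. There is a character $\xi$ of $\A^\times$ such that
\[\phi_N(Z(x)g)=\xi(x)\phi_N(g),\qquad|\xi(x)|=|x|^m,\qquad 2m=\sum_{k>0}k\dim\g_k-40.\]
\end{enumerate}
\end{proposition}
\begin{proof}
The constant term of $E(f,s)$ along $P$ is $f_s+M(s)f_s$. On vectors spherical outside $S$, the operator $M(s)$ is
\[\prod_{k=1}^5\frac{L_k^S(ks)}{L_k^S(1+ks)}\cdot\bigotimes_{v\in S}M_v(s).\]
By Lemma \ref{lem:conv} the scalar factor has a pole at $s=1$. A standard local intertwining operator does not vanish identically at any value of $s$, as one sees from functions supported on the big cell. So $M(s)$ has a pole at $s=1$, and so does $E(f,s)$.

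For cuspidal data on a maximal parabolic, poles with $\mathrm{Re}(s)>0$ are simple and have square-integrable residues \cite[IV.3.11]{MW95}. The residue map is equivariant, which gives (1). Statement (2) holds for $E(f,s)$ itself. The constant term of a nonzero residue is the residue of $M(s)f_s$. It is nonzero and cuspidal, with exponent $\rho_P-\varpi$. Since $\langle\varpi,Z\rangle=20$, this gives (3).
\end{proof}

We fix such a $\Pi$, and enlarge $S$ so that (1) holds outside $S$.

\section{Unitarity}\label{sec:unitary}
In this section we prove that $t_v$ is conjugate to an element of $S_5$ for every $v\notin S$.

\subsection{Spherical representations}\label{subsec:spherical}
For a nilpotent element $e$ of a complex reductive Lie algebra, let $h_e$ be a neutral element and $\B_e$ the Springer fiber. Let $E_{e,\eta}$ be the Springer representation attached to $e$ and a representation $\eta$ of its component group $A(e)$. We normalize so that a regular $e$ gives the trivial representation. We use two consequences of \cite{BoM}.
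\begin{enumerate}
\item[(S1)] Each constituent of $H^*(\B_e)$ is some $E_{e',\eta}$ with $e'\ge e$ in the closure order. In $H^*(\B_e)^{A(e)}$, the only one with $e'$ conjugate to $e$ is $E_{e,1}$.
\item[(S2)] If $e'\ge e$, then $E_{e',1}$ occurs in $H^*(\B_e)^{A(e)}$.
\end{enumerate}
For (S2), the multiplicity space of $E_{e',1}$ in $H^*(\B_e)$ is the stalk at $e$ of the intersection complex of the orbit closure of $e'$. Its lowest degree is a nonzero permutation representation of $A(e)$.

Now let $\Lambda$ be an irreducible spherical representation of $G(F_v)$. Write its Satake parameter as $uq_v^{\nu}$, with $u$ compact and $\nu$ real. The centralizer $H$ of $u$ in $\check G$ is connected, and its Dynkin diagram is a proper subdiagram of the extended diagram of $E_8$. Let $X$ be the irreducible spherical module with central character $\nu$ for the graded Hecke algebra of $H$. Let $e$ be a generic element of $\{x\in\h:[\nu,x]=x\}$. Then $\nu=h_e/2+\nu'$ with $\nu'$ orthogonal to $h_e$. The following facts come from \cite{KL,Lus89,BM89,BM93}; see also \cite{Ree}.
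\begin{enumerate}
\item[(H1)] $\Lambda$ is unitary if and only if $X$ is.
\item[(H2)] As a representation of $W_H$, the module $X$ is the space of invariants in $H^*(\B_e^H)$ of the centralizer of $(\nu,e)$ in $H$.
\item[(H3)] The action of the finite Hecke algebra on the Iwahori-fixed vectors of $\Lambda$ corresponds to $\Ind_{W_H}^WX$.
\end{enumerate}
Here (H2) expresses that the Iwahori--Matsumoto dual of $X$ is the standard module of the open orbit with the trivial local system.

\subsection{The Dirac inequality}
We use the following result of Barbasch, Ciubotaru and Trapa \cite[Section 5]{BCT}, which rests on \cite{Ciu12}.

\begin{theorem}\label{thm:dirac}
Let $\h$ be simple, and let $X$ be an irreducible unitary module for its graded Hecke algebra, with real central character $\nu$. Suppose that $X$ contains $E_{e,1}$, where $e$ has solvable centralizer in $\h$. Then $|\nu|^2\le|h_e/2|^2$. If equality holds, then $\nu$ is conjugate to $h_e/2$.
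\end{theorem}

The equality case holds because $X$ then has nonzero Dirac cohomology, which determines its central character.

For each simply laced simple $\h$ of rank at most $8$, define a nilpotent element $e_\h$ and a number $c(\h)=|h_{e_\h}/2|^2$ by the following tables.
\[\begin{array}{c|cccccccc}
\h&A_1&A_2&A_3&A_4&A_5&A_6&A_7&A_8\\\hline
e_\h&(2)&(3)&(4)&(5)&(6)&(6,1)&(6,2)&(6,3)\\
c(\h)&1/2&2&5&10&35/2&35/2&18&39/2
\end{array}\]
\[\begin{array}{c|cccccccc}
\h&D_4&D_5&D_6&D_7&D_8&E_6&E_7&E_8\\\hline
e_\h&(7,1)&(7,3)&(7,5)&(7,5,1,1)&(7,5,3,1)&E_6(a_3)&E_7(a_5)&E_8(a_7)\\
c(\h)&14&15&19&19&20&18&39/2&20
\end{array}\]
Each $e_\h$ has solvable centralizer.

\begin{lemma}\label{lem:gap}
\begin{enumerate}
\item If $e\in\h$ is nilpotent and $|h_e/2|^2<28$, then $e\le e_\h$.
\item For any proper subdiagram of the extended diagram of $E_8$, the sum of $c$ over the components is at most $20$.
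\end{enumerate}
\end{lemma}
\begin{proof}
(1) In type $A$, a partition $\lambda$ has $|h_e/2|^2=\sum(\lambda_i^3-\lambda_i)/12$. So all parts are at most $6$, and the claim follows. In type $D$ the formula is $\sum(\lambda_i^3-\lambda_i)/24$. Since even parts come in pairs and $\sum\lambda_i\le16$, we get $\lambda_1\le7$ and $\lambda_1+\lambda_2\le12$. The number of parts is even, so $\lambda$ is dominated by the partition in the table. In type $E$, the closure diagrams show that an orbit not below $e_\h$ lies above $A_6$ or above $D_5$. These have $|h/2|^2=28$ and $30$, and $|h|$ increases along the closure order.

(2) The extended diagram has three legs, with $1$, $2$ and $5$ nodes. If the branch node is deleted, the sum is at most $c(A_1)+c(A_2)+c(A_5)=20$. Otherwise, suppose the component of the branch node contains $j$ nodes of the long leg. For $j=0,\dots,5$, this component and the rest of the short legs contribute at most
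\[10,\quad15,\quad18,\quad39/2,\quad20,\quad20,\]
the values for $A_4,D_5,E_6,E_7,E_8,D_8$. The rest of the long leg contributes at most $10,\,5,\,2,\,1/2,\,0,\,0$.
\end{proof}

\subsection{The Satake parameters}

\begin{proposition}\label{prop:satake}
For $v\notin S$, the element $t_v$ is conjugate in $\check M$ to an element $\sigma_v\in S_5$.
\end{proposition}
\begin{proof}
Write $t_v=uq_v^{\beta}$ with $u$ compact and $\beta$ real. The central characters are unitary, so $\beta$ lies in $\mathfrak{sl}_4\oplus\mathfrak{sl}_5$ and is orthogonal to $\varpi$. Its nine diagonal entries are less than $1/2$ in absolute value. Hence $\nu=\beta-\varpi$ satisfies
\[|\nu|^2=20+|\beta|^2<28.\]
Apply subsection \ref{subsec:spherical} to the unitary representation $\Pi_v$. By (H1) the module $X$ is unitary. So $\nu$ has no component in the center of $\h$, and $X$ is a tensor product of unitary spherical modules $X_i$ for the simple factors $\h_i$. Write $\nu=\sum\nu_i$ and $e=\sum e_i$ accordingly.

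We have $|h_{e_i}/2|^2\le|\nu_i|^2<28$, so $e_i\le e_{\h_i}$ by Lemma \ref{lem:gap}. By (H2) and (S2), $X_i$ contains the Springer representation of $e_{\h_i}$. Theorem \ref{thm:dirac} and Lemma \ref{lem:gap} now give
\[20+|\beta|^2=\sum_i|\nu_i|^2\le\sum_ic(\h_i)\le20.\]
Thus $\beta=0$, and equality holds for each $i$. It follows that $-2\varpi=2\nu$, and hence $2\varpi$, is the neutral element of an $\mathfrak{sl}_2$-triple in $\h$. The nilpositive element of such a triple is a generic element of $\check\g_1$. It is fixed by $u=t_v$.
\end{proof}

By Lemma \ref{lem:S5}, the Satake parameters of $\pi_4$ and $\pi_5$ are $z_v^{-2}\rho_4(\sigma_v)$ and $z_v\rho_5(\sigma_v)$ for some $z_v\in\C^\times$. Taking determinants shows that $z_v$ is the Satake parameter of $\mu=\omega_4^{-2}\omega_5^{-3}$. We replace $(\pi_4,\pi_5)$ by $(\pi_4\otimes\mu^2,\pi_5\otimes\mu^{-1})$, which does not change $\pi$. From now on the Satake parameters are $\rho_4(\sigma_v)$ and $\rho_5(\sigma_v)$.

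By \eqref{eqn:irreps} and Kim's exterior square lift \cite{Kim03}, for every irreducible representation $\rho$ of $S_5$ there is an isobaric sum $\pi(\rho)$ of unitary cuspidal representations with Satake parameters $\rho(\sigma_v)$. Define
\[\Theta=\boxplus_\rho\ \pi(\rho)^{\boxplus\dim\rho}.\]
This is an automorphic representation of $\GL_{120}(\A)$. Its Satake parameter at $v$ is the image of $\sigma_v$ in the regular representation.

\begin{lemma}\label{lem:split}
There are infinitely many $v$ with $\sigma_v=1$.
\end{lemma}
\begin{proof}
None of the $L^S(s,\pi(\rho))$ vanishes at $s=1$ \cite{JS76}, and the one for $\rho=1$ has a pole. So
\[\log L^S(s,\Theta)=120\sum_{\sigma_v=1}q_v^{-s}+O(1)\]
is unbounded as $s\to1^+$.
\end{proof}

\section{Unramified Fourier coefficients}\label{sec:local}
In this section we relate the two copies of $S_5$ at one place. The residue characteristic is assumed to be sufficiently large throughout.

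\subsection{Finite groups}
Let $k$ be the residue field. For an irreducible representation $E$ of $W$, let $R_E$ be the corresponding principal series representation of $G(k)$, with $R_1$ trivial. Let $b(E)$ be the least degree in which $E$ occurs in the symmetric algebra of the reflection representation. Let $a(E)\le b(E)$ be Lusztig's invariant, the dimension of the Springer fiber of the special orbit attached to the family of $E$. Write $\varepsilon$ for the sign character.

Let $E_0=E_{\check e,1}$, the special representation $\phi_{4480,16}$. It satisfies $E_0\otimes\varepsilon\simeq E_0$ and $b(E_0)=16$. Its generic degree has denominator $120$. Since $\Orb$ is the Richardson orbit of $P$, the representation $E_0$ occurs in $\Ind_{W_M}^W\varepsilon$, and hence in $\Ind_{W_M}^W1$.

For generic $w\in\g_{-1}(k)$, the representation $\Gamma_w=\Ind_{N(k)}^{G(k)}\psi_w$ is Kawanaka's generalized Gelfand--Graev representation. We need two statements from Lusztig's theorem on wave front sets \cite[Section 11]{Lus92}; see also \cite[Section 15]{Tay}.
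\begin{enumerate}
\item[(G1)] If $R_E$ occurs in $\Gamma_w$, then $a(E\otimes\varepsilon)\le16$.
\item[(G2)] If $R$ is irreducible, with wave front set $\Orb$ and generic denominator $n_R$, then
\[\sum_w\,[M_w(\overline k):M_w(k)]\,\langle R,\Gamma_w\rangle=120/n_R,\]
where the sum is over the generic $M(k)$-orbits.
\end{enumerate}

\begin{lemma}\label{lem:finite}
$R_{E_0}$ occurs in $\Gamma_w$ if and only if $w$ is split. In that case it is the only irreducible constituent of $\Gamma_w$ with a nonzero $\overline P(k)$-fixed vector.
\end{lemma}
\begin{proof}
For $R=R_{E_0}$ the right side of (G2) is $1$. The index on the left is $1$ only for the split orbit. This proves the first statement.

Since $R_{E_0}$ has a $\overline P(k)$-fixed vector, it remains to show that $\langle\Ind_{\overline P(k)}^{G(k)}1,\Gamma_w\rangle=1$. This number counts the $N(k)$-orbits of conjugates $P'$ of $\overline P$ such that $\psi_w$ is trivial on $(N\cap P')(k)$. By the Bruhat decomposition, each orbit contains a $P'$ whose Lie algebra $\p'$ is graded. The condition then says that $w$ is orthogonal to $\p'\cap\g_1$, so that $w$ lies in the nilradical of $\p'$. As $w$ is a Richardson element, its centralizer in $G$ permutes such $P'$ transitively. That centralizer is contained in the Jacobson--Morozov parabolic $\overline P$. So $P'=\overline P$.
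\end{proof}

\subsection{The local statement}
Let $\mathfrak o$ be the ring of integers of $F_v$, and assume that $\psi_v$ has conductor $\mathfrak o$.

\begin{proposition}\label{prop:local}
Let $\sigma\in S_5$, and let $\Lambda$ be the irreducible spherical representation of $G(F_v)$ with Satake parameter $\sigma q_v^{-\varpi}$. Let $w\in\g_{-1}(\mathfrak o)$ have generic reduction $\overline w$. Suppose there is an $(N(F_v),\psi_w)$-equivariant functional $\ell$ on $\Lambda$ that is nonzero on the spherical vector. Then $\sigma=1$ if and only if $\overline w$ is split.
\end{proposition}
\begin{proof}
Let $x_0$ be the spherical vector, let $z$ be the value of $Z$ at a uniformizer, and put $\K=z^{-1}G(\mathfrak o)z$. Let $\K_1$ be the first congruence subgroup of $\K$, so that $\K/\K_1\simeq G(k)$. The group $\K\cap\overline P$ lies in $G(\mathfrak o)$, so it fixes $x_0$. The character $\psi_w$ is trivial on $\K_1\cap N$, and on $\K\cap N$ it induces the character $\psi_{\overline w}$ of $N(k)$.

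Let $x_1$ be the average of $x_0$ over $\K_1$. By the Iwahori factorization it is also the average over $\K_1\cap N$. Hence $\ell(x_1)=\ell(x_0)\ne0$. Moreover, $x_1$ is fixed by $\overline P(k)$. So some irreducible constituent of $\Lambda^{\K_1}$ has a $\overline P(k)$-fixed vector and occurs in $\Gamma_{\overline w}$. Write it as $R_E$.

Let $H$ be the centralizer of $\sigma$. The parameter $\sigma q_v^{-\varpi}$ is conjugate to $\sigma q_v^{\varpi}$, and $\check e$ is distinguished in $\h$. By (H2) and (H3), $E$ occurs in $\Ind_{W_H}^WE'$ for some constituent $E'=E_{e',\eta}$ of $H^*(\B_{\check e}^H)^{A_H(\check e)}$. By (S1), $e'\ge\check e$. The special orbit $e''$ attached to the family of $E'$ satisfies $e''\ge e'$ \cite[Proposition 2.2]{GM}. If $d$ denotes Lusztig--Spaltenstein duality in $\h$, then
\begin{equation}\label{eqn:a}
a(E'\otimes\varepsilon)=\dim\B^H_{d(e'')}\ge\dim\B^H_{d(\check e)}.
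\end{equation}

Suppose $\sigma=1$. Then $E=E'$, and the right side of \eqref{eqn:a} is $16$. By (G1) equality holds. Since $d$ is injective on special orbits, $e''$ and $e'$ are conjugate to $\check e$. So $E=E_0$ by (S1), and $\overline w$ is split by Lemma \ref{lem:finite}.

Suppose $\sigma\ne1$. The six possible pairs $(H,\check e)$ are listed in \cite{Som}:
\[\begin{array}{c|c|c|c}
H&\check e&d(\check e)&\dim\B^H_{d(\check e)}\\\hline
E_7+A_1&E_7(a_5)+A_1&D_4(a_1)&16+1\\
D_8&(7,5,3,1)&(3^4,1^4)&18\\
E_6+A_2&E_6(a_3)+A_2&A_2&15+3\\
D_5+A_3&(7,3)+A_3&(2^2,1^6)&13+6\\
A_5+A_2+A_1&\text{regular}&0&19\\
A_4+A_4&\text{regular}&0&20
\end{array}\]
Here $d(\check e)$ is zero in every factor of type $A$. In each case $b(E\otimes\varepsilon)\ge b(E'\otimes\varepsilon)\ge17$, by \eqref{eqn:a}. So $E\ne E_0$, and $\overline w$ is not split by Lemma \ref{lem:finite}.
\end{proof}

\section{Existence of a generic Fourier coefficient}\label{sec:nonvanishing}
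In this section we prove that $\phi_w\ne0$ for some $\phi\in\Pi$ and some generic $w$.

\subsection{Whittaker pairs}
A \emph{Whittaker pair} $(Y,w)$ in $\g(F)$ consists of a semisimple element $Y$ with rational eigenvalues and an element $w$ with $[Y,w]=-2w$. Write $\g^Y_{r}$ for the eigenspaces of $Y$ and $\g^w$ for the centralizer of $w$. Let $\FC_{Y,w}\phi$ be the Fourier coefficient of $\phi$, for the character defined by $w$, along the unipotent group with Lie algebra $\g^Y_{>1}\oplus(\g^Y_1\cap\g^w)$. We say that $w$ \emph{occurs} in $\Pi$ if $\FC_{h,w}$ is nonzero on $\Pi$, where $h$ is a neutral element for $w$. For generic $w\in\g_{-1}$ one has $\FC_{2Z,w}\phi=\phi_w$. Call $w$ \emph{maximal} if it occurs and no element of a strictly larger geometric orbit occurs.

The next theorem is due to Gomez--Gourevitch--Sahi \cite{GGS17,GGS21} and to Gourevitch--Gustafsson--Kleinschmidt--Persson--Sahi \cite{GGKPS}.

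\begin{theorem}\label{thm:pairs}
\begin{enumerate}
\item If $\FC_{Y,w}$ is nonzero on $\Pi$ for some $Y$, then $w$ occurs.
\item If $w$ is maximal, then $\FC_{Y,w}$ is nonzero on $\Pi$ for every $Y$.
\item Let $w$ be maximal, and let $(Y,w)$ and $(Y',w)$ be Whittaker pairs with $[Y,Y']=0$. Suppose that $\g^w\cap\g^Y_{\ge1}=0$ and $\g_1^Y=\g_1^{Y'}=0$. Put $V=\exp(\g^Y_{>1}\cap\g^{Y'}_{<1})$. Then for $\phi\in\Pi$,
\[\FC_{Y,w}\phi(g)=\int_{V(\A)}\FC_{Y',w}\phi(ug)\,du.\]
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:bounds}
Every element that occurs in $\Pi$ lies in $\overline\Orb$. Some element of the orbit $A_4+A_3$ occurs.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:split} there is a place $v$ of large residue characteristic with $\sigma_v=1$. Then $\Pi_v$ is the spherical representation with parameter $q_v^{h_{\check e}/2}$. By Ciubotaru--Mason-Brown--Okada \cite{CMBO}, its geometric wave front set is the dual of the orbit of $\check e$, which is $\Orb$. If $w$ occurs in $\Pi$, then $\Pi_v$ has a generalized Whittaker model for $w$. So $w\in\overline\Orb$, by M\oe glin--Waldspurger \cite{MW87}.

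The constant term $\phi_N$ is a nonzero cusp form on $M$, whose derived group is $\SL_4\times\SL_5$. So it has a nonzero Whittaker coefficient. This is a coefficient $\FC_{Y,w}\phi$ with $w$ regular nilpotent in $\g_0$. Apply Theorem \ref{thm:pairs}(1).
\end{proof}

\subsection{The intermediate orbits}
The orbit $A_4+A_3$ has dimension $200$. The orbits $\Orb'$ with $A_4+A_3\le\Orb'<\Orb$ are the six in the table below.

\begin{lemma}\label{lem:isotropic}
If $w\in\g(F)$ lies in one of these six orbits, then the centralizer $C$ of an $\mathfrak{sl}_2$-triple over $F$ containing $w$ has a nontrivial $F$-split torus.
\end{lemma}
\begin{proof}
We first work over $\overline F$. The center of the Bala--Carter Levi subgroup $L$ of $w$ is a maximal torus of $C^0$. We choose a simple factor $C_1\simeq\SL_2$ of $C^0$. Let $U$ be the weight space in $\g$ of weight one for $C_1$ and weight zero for the other factor, if there is one. The table gives $U$ as a representation of $L$, and the Jordan blocks of $w$ on $U$.
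\[\begin{array}{c|c|c|l}
\text{orbit}&C^0&U&\text{Jordan blocks}\\\hline
A_4+A_3&A_1&10\otimes4&10,8,6,6,4,4,2\\
D_5(a_1)+A_2&A_1&16\otimes3&10,8,8,6,6,4,4,2\\
E_6(a_3)+A_1&A_1&27\otimes2&10,8,8,6,6,6,4,4,2\\
E_7(a_5)&A_1&56&10,8,8,6,6,6,4,4,4\\
A_5+A_1&2A_1&20&10,6,4\\
D_6(a_2)&2A_1&32&10,8,6,4,4
\end{array}\]
In the first four rows, $w$ is even in $L$ but not in $G$. So the element $-1$ of the triple is a nontrivial central element of $C^0$. Thus $C^0\simeq\SL_2$, and $U$ is the first graded piece of a maximal parabolic. In the last two rows, $C_1$ is the last factor of the subsystem $A_5+A_2+A_1$ or $D_6+A_1+A_1$. The Jordan blocks follow from the Clebsch--Gordan rule. For this one uses that $E_6(a_3)$ and $E_7(a_5)$ are regular in $A_5+A_1$ and $A_5+A_2$, and that $D_5(a_1)$ and $D_6(a_2)$ are regular in $B_3+B_1$ and $B_3+B_2$.

In every row the block of size $10$ appears once. Let $T$ be the multiplicity space in $\g$ of the ten-dimensional representation of the triple. It is a representation of $C$ defined over $F$. Its irreducible summands that have odd weights for $C_1$, and even weights for the other factor, each contain the weight of $U$. So there is exactly one such summand. It is therefore defined over the field of definition $F'$ of $C_1$. The Tits algebra of this summand is the quaternion algebra of $C_1$, which must then be split. So $C_1\simeq\SL_2$ over $F'$, and $C^0$ is isotropic over $F$.
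\end{proof}

\subsection{Nonvanishing}

\begin{proposition}\label{prop:nonvanishing}
There is a generic $w\in\g_{-1}(F)$ such that $\phi\mapsto\phi_w$ is nonzero on $\Pi$.
\end{proposition}
\begin{proof}
Suppose not. By Lemma \ref{lem:bounds}, there is a maximal $w$ in one of the six intermediate orbits. Let $h$ be a neutral element for $w$. By Lemma \ref{lem:isotropic}, some nontrivial $F$-rational cocharacter $Z'$ commutes with the triple. For large $t$, the coefficient $\FC_{h+tZ',w}$ factors through the constant term along the parabolic defined by $Z'$. It is nonzero by Theorem \ref{thm:pairs}(2). By Proposition \ref{prop:residue}(2), the centralizer of $Z'$ is conjugate to $M$. So we may assume $w,h\in\g_0$. The orbit of $w$ is then at most $A_4+A_3$, and so $w$ is regular in $\g_0$.

Let $\g(i,k)$ be the $i$-eigenspace of $h$ on $\g_k$, and let $d(i,k)$ be its dimension. This dimension is unchanged when $i$ or $k$ changes sign, and $d(1,0)=0$. Put
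\[D_0=\sum_{k>0}k\,d(0,k),\qquad D_1=\sum_{k>0}k\,d(1,k),\qquad D=\sum_{k>0}\sum_{i\ge2}k\,d(i,k).\]
Take $Y=h+\delta Z$ and $Y_\pm=h\pm tZ$, with $\delta>0$ small and $t$ large, both rational. Since $h$ has no positive eigenvalue on $\g^w$, Theorem \ref{thm:pairs}(3) applies to $(Y,Y_+)$ and to $(Y,Y_-)$. It gives
\[\FC_{Y,w}\phi(g)=\int_{V_\pm(\A)}\FC_{Y_\pm,w}\phi(ug)\,du,\]
where
\[\mathrm{Lie}(V_+)=\bigoplus_{i\ge2,\ k<0}\g(i,k),\qquad\mathrm{Lie}(V_-)=\bigoplus_{i\ge1,\ k>0}\g(i,k).\]

The coefficient $\FC_{Y_+,w}$ factors through the constant term along $P$. So it transforms by $\xi(x)$ under left translation by $Z(x)$. Likewise $\FC_{Y_-,w}$ factors through the constant term along $\overline P$, and transforms by $\xi(x)^{-1}$. Changing variables in the two integrals, we find that $\FC_{Y,w}\phi$ transforms both by $\xi(x)|x|^{-D}$ and by $\xi(x)^{-1}|x|^{D+D_1}$. It is nonzero for some $\phi$, by Theorem \ref{thm:pairs}(2). Hence $2m=2D+D_1$.

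On the other hand, Proposition \ref{prop:residue}(3) gives $2m=2D+2D_1+D_0-40$. So
\[D_0+D_1=40.\]
But $d(0,k)+d(1,k)$ is the number of Jordan blocks of $w$ on $\g_k$. By \eqref{eqn:grading}, these numbers are $7,6,4,2,1$ for $k=1,\dots,5$. Therefore
\[D_0+D_1=7+12+12+8+5=44,\]
a contradiction.
\end{proof}

\section{Proof of the main results}\label{sec:final}
In this section we identify $\sigma_v$ with Frobenius. Let $w$ be any generic element for which $\phi\mapsto\phi_w$ is nonzero on $\Pi$. One exists by Proposition \ref{prop:nonvanishing}. Put $K=K_w$ and $\gamma_v=\kappa_K(\Fr_v)$.

Choose $\phi\in\Pi$ and $g\in G(\A)$ with $\phi_w(g)\ne0$. For almost all $v$, the form $\phi$ is spherical at $v$ and $g_v$ is integral. Also, $w$ has generic reduction, and Frobenius acts on its five points as $\gamma_v$. Proposition \ref{prop:local} applies at these places. After enlarging $S$, we have
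\begin{equation}\label{eqn:split}
\sigma_v=1\iff\gamma_v=1\qquad(v\notin S).
\end{equation}
We may assume that the finite places in $S$ are all those above a finite set of rational primes.

\subsection{The orders of the Frobenius elements}\label{subsec:orders}
The proof of the next proposition adapts the strong multiplicity one arguments for the Selberg class of Kaczorowski--Perelli \cite{KP} and Soundararajan \cite{Sou}.

\begin{proposition}\label{prop:orders}
For $v\notin S$, the elements $\sigma_v$ and $\gamma_v$ have the same order. Moreover, $\Theta$ has infinitesimal character zero at every infinite place.
\end{proposition}
\begin{proof}
Let $\mathrm{reg}$ be the regular representation of $S_5$, and let $\chi$ be a Hecke character of finite order. Consider the quotient of completed $L$-functions
\[R(s)=\frac{\Lambda(s,\Theta\otimes\chi)}{\Lambda(s,(\mathrm{reg}\circ\kappa_K)\otimes\chi)}.\]
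The denominator is a power of a Hecke $L$-function of the splitting field of $K$. So $R$ is a quotient of entire functions of order one. By the functional equations, its divisor is stable under $s\mapsto1-\overline s$. Every local factor above is holomorphic and nonzero for $\mathrm{Re}(s)\ge1/2$; see \cite{JS81,LRS}.

For $v\notin S$ and $j\ge1$, set
\[\Delta(v,j)=\tr\mathrm{reg}(\sigma_v^j)-\tr\mathrm{reg}(\gamma_v^j)\in\{0,\pm120\}.\]
By \eqref{eqn:split}, $\Delta(v,1)=0$. So the Euler product for $R$ converges absolutely for $\mathrm{Re}(s)>1/2$. Hence all zeros and poles of $R$ lie on the line $\mathrm{Re}(s)=1/2$.

We claim that there are finitely many. Suppose $R$ has order $m_i\ne0$ at $1/2+\sqrt{-1}\,y_i$, for distinct real numbers $y_1,\dots,y_J$. Put $c_v=\Delta(v,2)\chi(v)^2$, where $\chi(v)=0$ if $\chi$ is ramified at $v$. The terms with $j\ge3$ stay bounded near the line. So, as $\delta\to0^+$,
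\[\mathrm{Re}\sum_vc_v\,q_v^{-1-\delta-2\sqrt{-1}\,y_i}=2m_i\log\delta+O(1).\]
Since $\zeta_F$ has no zero or pole on $\mathrm{Re}(s)=1$ away from $s=1$, we also have
\[\sum_vq_v^{-1-\delta}\Big|\sum_im_iq_v^{-2\sqrt{-1}\,y_i}\Big|^2=\Big(\sum_im_i^2\Big)\log(1/\delta)+O(1).\]
Multiply the first estimate by $m_i$, sum over $i$, and apply Cauchy--Schwarz. This gives $2\sum m_i^2\le120(\sum m_i^2)^{1/2}$, so $J\le3600$.

It follows that $R(s)=e^{cs}Q(s)$, where $Q$ is a rational function with divisor on $\mathrm{Re}(s)=1/2$. Write $R=R_\infty R_f$ for the factorization into infinite and finite parts. The two $L$-functions have the same degree. So by Stirling's formula, $R_\infty'/R_\infty$ has a limit as $\mathrm{Im}(s)\to\infty$ along $\mathrm{Re}(s)=2$. The same is then true of $R_f'/R_f$. But $R_f'/R_f$ is an absolutely convergent Dirichlet series without constant term. Being almost periodic, it must vanish. Thus $R_f=1$.

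Fix a rational prime $p$ not below $S$. Comparing coefficients of $p^{-ns}$, we get
\[\sum_{v\mid p,\ q_v^j=p^n}\Delta(v,j)\,\chi(v)^j\log q_v=0\]
for all $\chi$ of finite order unramified above $p$. By Chevalley's theorem on $S$-units \cite{Che}, the maps $\chi\mapsto\chi(v)^j$ are distinct characters of the group of such $\chi$. They are therefore linearly independent, and every $\Delta(v,j)$ is zero. This is the first assertion.

Finally, take $\chi=1$. Then $R_\infty=e^{cs}Q(s)$ has no zero or pole on $\mathrm{Re}(s)=1/2$, so it has none at all. Hence the gamma factor of $\Theta$ is a product of factors $\Gamma_\R(s)$ and $\Gamma_\R(s+1)$, as the gamma factor of a Dedekind zeta function is. The exponents of the infinite components of $\Theta$ have real parts less than $1/2$ in absolute value. So their parameters are trivial on $\C^\times$.
\end{proof}

\subsection{The theorems}

\begin{proof}[Proof of Theorem \ref{thm:main}]
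Assume (1). Elements of $S_5$ of the same order are conjugate, except for the two classes of involutions. The character of $\rho_5$ takes the value $1$ on both of these. So by Proposition \ref{prop:orders}, the normalized $\pi_5$ corresponds to $\rho_5\circ\kappa_K$. Since $L^S(s,\pi_5\times\widetilde\pi_5)$ has a simple pole at $s=1$, the representation $\rho_5\circ\kappa_K$ is irreducible. The image of $\kappa_K$ therefore has more than $25$ elements, and so is $A_5$ or $S_5$. In particular, $K$ is a field.

The quadratic Hecke character $\omega_4\cdot(\sgn\circ\kappa_K)$ has the value $\sgn(\sigma_v)\sgn(\gamma_v)$ at $v$. This can be $-1$ only if $\gamma_v$ is an involution. Such places have density at most $1/4$, so the character is trivial. Hence $\sigma_v$ and $\gamma_v$ are conjugate for all $v\notin S$. This proves (2). The statement on infinite places follows from Proposition \ref{prop:orders}, since $\pi_4$ and $\pi_5$ are summands of $\Theta$.

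Assume (2). Then $L^S(s,\pi_4\otimes\wedge^2\pi_5)$ is a partial Artin $L$-function. It has a pole at $s=1$ because $\rho_4\otimes\wedge^2\rho_5$ contains the trivial representation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fourier}]
The first statement and part (1) are Proposition \ref{prop:residue} and Lemma \ref{lem:bounds}. The argument just given applies to every generic $w$ with a nonzero coefficient. So all such $K_w$ have the same splitting field, with Galois group $A_5$ or $S_5$. Each of these groups has one conjugacy class of subgroups of index five, so $K_w\simeq K$. Conversely, the generic $w$ with $K_w\simeq K$ form a single $M(F)$-orbit, and their coefficients are translates of one another.
\end{proof}

\subsection{The corollaries}

\begin{proof}[Proof of Corollary \ref{cor:GL2}]
Let $\omega,\omega'$ be the central characters, and put $\Sigma=\Sym^3\tau\simeq\Sym^3\tau'$. By \cite{Kim03},
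\[\wedge^2\Sigma=(A^4\tau\otimes\omega^3)\boxplus\omega^3=(A^4\tau'\otimes\omega'^3)\boxplus\omega'^3.\]
As $A^4\tau$ is cuspidal, we get $\omega^3=\omega'^3$ and $A^4\tau\simeq A^4\tau'$. Twisting $\tau'$ by a cubic character does not change $\Sigma$, so we may assume $\omega=\omega'$.

Neither $\tau$ nor $\tau'$ is dihedral, and they are not twists of each other. So $\pi_4=(\tau\boxtimes\tau')\otimes\omega^{-1}$ is cuspidal \cite{Ram00}. Put $\pi_5=A^4\tau$. Both $\pi_4$ and $\pi_5$ have trivial central character. On Satake parameters we have
\[\Sigma\otimes\Sigma\otimes\omega^{-3}=\wedge^2\pi_5\oplus\pi_5\oplus1.\]
Now tensor with $\pi_4$, and pair one copy of $\Sigma$ with $\tau$ and the other with $\tau'$. The Clebsch--Gordan rule gives
\[L^S(s,\pi_4\otimes\wedge^2\pi_5)\,L^S(s,\pi_4\times\pi_5)\,L^S(s,\pi_4)=L^S\big(s,(\pi_5\boxplus A^2\tau)\times(\pi_5\boxplus A^2\tau')\big).\]
The right side has a pole at $s=1$, because $\pi_5$ is self-dual and Rankin--Selberg $L$-functions do not vanish there. The last two factors on the left are holomorphic at $s=1$. So Theorem \ref{thm:main} applies, with $\mu=1$. Since $\sgn\circ\kappa_K=\omega_4$ is trivial, the Galois group is $A_5$.

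The statement on orders follows because $\rho_5$ is faithful on $A_5$ and $A^4$ is faithful on $\PGL_2(\C)$. Finally, $A^4\tau$ has infinitesimal character zero, which for a Maass form means eigenvalue $1/4$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:examples}]
The two embeddings of $A_5$ in $\PGL_2(\C)$ give projective Galois representations. They lift to two-dimensional Artin representations $r$ and $r'$. By the hypothesis on real places, these are totally odd. They are therefore automorphic, by Khare--Wintenberger \cite{KW} for $F=\Q$ and by Pilloni--Stroh \cite{PS} in general. Up to twists, $\rho_4\circ\kappa_K$ is $r\otimes r'$ and $\rho_5\circ\kappa_K$ is $\Sym^4r$. These are automorphic by \cite{Ram00,Kim03}, and cuspidal because they are irreducible. Now apply Theorems \ref{thm:main} and \ref{thm:fourier}.
\end{proof}

\end{document}
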